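# Discounted repeated games are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any rational discount factor. We prove that no algorithm decides whether a given vector is an equilibrium payoff of a finite repeated game. No algorithm approximates the best equilibrium payoff within a fixed constant, either. This holds for ordinary two-player games with observed actions and mixed strategies. It also holds in pure strategies for two players who observe one noisy bit, and for three players who observe actions and a public randomization device. So each of the three restrictions behind the exact algorithm of Abreu and Sannikov is necessary.

## 1. The problem and the results

Xiao and van der Schaar [14] design deviation-proof spectrum-sharing policies for impatient users with one noisy bit of feedback. They point to a basic gap in the general theory. Abreu, Pearce and Stacchetti [1] characterize the set $E$ of equilibrium payoffs as the largest self-generating set, but give no finite construction of it. Without one, "we do not know what payoff vectors can be achieved at the equilibria or how to achieve them" [14]. We show that neither question has a general algorithmic answer.

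**Previous results.**

- Efficient equilibria at a fixed discount factor have been constructed for special resource-sharing games [13, 14]. Special classes of mixed equilibria are constructed in [4].
- In general, $E$ is a decreasing limit of outer approximations [1]. Inner approximations [9] and algorithms for $\varepsilon$-equilibria [7, 8] are known. They come with no general bound on the distance to $E$.
- For two players, perfect monitoring and pure strategies, with public randomization, Abreu and Sannikov [2] show that $E$ has at most $3|A|$ extreme points, where $A$ is the set of action profiles. Membership in $E$ is then decidable by Tarski's theorem. Abreu, Brooks and Sannikov [3] extend this approach to stochastic games, and give a three-player repeated game with infinitely many extreme equilibrium payoffs.
- The existence of a Nash equilibrium with prescribed payoffs is undecidable for terminal-reward games on graphs. This is known for ten players, even in stopping games [12, 7], and for three players when actions are unobserved [5]. These reductions store a program in the state graph. For discounted-sum graph games, the problem is known to be at least as hard as the open target discounted-sum problem [6].

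We know of no earlier undecidability result for the equilibrium payoffs of a finite discounted repeated game.

**New results.** We study three models. Each drops one restriction of [2].

- **(I)** There are two players, using pure public strategies. The public signal has two values, both of positive probability after every action profile. This is the kind of feedback used in [13, 14].
- **(II)** There are two players, using behavior strategies, and actions are observed. This is the ordinary repeated bimatrix game.
- **(III)** There are three players, using pure strategies and public randomization, and actions are observed.

In (I) and (II), public randomization may be allowed or forbidden. "Equilibrium" may mean Nash or perfect (public) equilibrium. Payoffs are the averages $(1-\delta)\sum_t\delta^tu(a^t)$. All games are finite and have rational data.

**Theorem 1.** Fix a rational $\delta\in(0,1)$ and one of the three models. From a two-counter machine and a rational $\eta\in(0,1)$, one can compute a game whose stage payoffs have absolute value at most $3/(1-\delta)^2$, such that:

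- **(a)** If the machine runs forever from empty counters, some equilibrium gives player 1 the payoff $1$ and everyone else at least $0$. In model (I) it gives both players $1$.
- **(b)** If the machine halts, every equilibrium gives every player at most $\eta$.

**Theorem 2.** Fix a rational $\delta\in(0,1)$.

- **(a)** In each model there is a single game whose set of rational equilibrium payoffs is $\Pi^0_1$-complete, and hence undecidable.
- **(b)** In models (I) and (II) without public randomization, some game has a rational equilibrium payoff that no computable equilibrium attains.

By Theorem 1, no algorithm approximates $E$ within Hausdorff distance $1/3$, or the best total payoff within $1/3$.

A repeated game is also a concurrent stopping game with one nonterminal vertex: after profile $a$, stop with probability $1-\delta$ and pay $u(a)$. So the constrained existence problem of [7] is undecidable with two players and one nonterminal vertex.

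**Method.** Like Ummels and Wojtczak [12], we store counters in equilibrium payoffs. A repeated game has no states, so the program must be stored there too. We build a convex set $C\supseteq E$ whose boundary contains a curved arc for each instruction. A point on such an arc can be generated only by executing that instruction.

## 2. Preliminaries

Vector inequalities are coordinatewise. We write $\mathbf 1_k$ for the $k$th unit vector and $\mathbf 1$ for the all-ones vector. Every parameter below is a rational number chosen to meet finitely many semialgebraic conditions. It can therefore be found by search, using Tarski's decision procedure.

### 2.1 Self-generation

A set $W$ *generates* $v$ if there is a map $w$ from public outcomes to $W$ such that $v$ is a Nash payoff of the one-shot game $(1-\delta)u+\delta\,\mathbb E w$. The one-shot equilibrium must be pure in models (I) and (III). Let $B(W)$ be the set of generated vectors.

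We use the following standard facts ([1]; [10, Chapters 2 and 7]). With public randomization:

- The set $E$ of perfect equilibrium payoffs is compact, and $E=\operatorname{conv}B(E)$.
- Every bounded $W\subseteq\operatorname{conv}B(W)$ lies in $E$.
- $E$ is the intersection of the iterates of $\operatorname{conv}B$, started at a cube containing all stage payoffs.

Without public randomization, the same facts hold with "conv" omitted.

In the proofs, $E$ allows public randomization. The equilibria we construct in (I) and (II) do not use it, so both variants are covered.

Nash and perfect equilibrium payoffs coincide in all our games. In (I), every public history is reached. In (II) and (III), a stage equilibrium will hold all players to their minmax payoffs, and it can be played off the equilibrium path.

### 2.2 Automata

An *automaton* has finitely many states and rules. Its configurations are the pairs $(q,x)$ with $q$ a state and $x\in[0,1]$.

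A rule at $q$ has a *guard* $J\subseteq[0,1]$, which is a closed rational interval or a point. It also has two successors $(q_1,\varphi_1x)$ and $(q_2,\varphi_2x)$, possibly equal. The maps $\varphi_m$ are increasing, rational and affine, and send $J$ into $[0,1]$.

The *safe* configurations form the largest set in which every $(q,x)$ has a rule with $x\in J$ and both successors in the set.

**Lemma 1.** From a possibly nondeterministic two-counter machine, one can compute an automaton whose states include the instructions, with the following property. The configuration $(q,2^{-a}3^{-b})$ is safe if and only if the machine has an infinite run from instruction $q$ with counters $a,b$. All maps are multiplications by numbers $\alpha\in\{\frac13,\frac12,1,2,3\}$.

*Proof.* For each nonempty $\Pi\subseteq\{2,3\}$, add a state $T_\Pi$. It has a rule with guard $\{1\}$ and successor $(T_\Pi,x)$. For each $k\in\Pi$, it also has a rule with guard $[0,1/k]$ and successor $(T_\Pi,kx)$. For $x>0$, the configuration $(T_\Pi,x)$ is safe exactly when $1/x$ is a product of primes in $\Pi$.

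Let $k$ be the prime of a counter and $k'$ the other prime. An increment leading to instruction $q'$ has successor $(q',x/k)$. The instruction "if zero go to $q'$, otherwise decrement and go to $q''$" has two rules:

- guard $[0,1]$, with successors $(q',x)$ and $(T_{\{k'\}},x)$;
- guard $[0,1/k]$, with successors $(q'',kx)$ and $(T_{\{2,3\}},kx)$.

A nondeterministic jump has one rule per choice, and a halting instruction has no rule. The tests permit exactly the legal transitions. ∎

We write $q_0$ for the initial instruction.

### 2.3 Planar networks

A *network* is an automaton whose states, called *nodes*, are arcs $\gamma:[0,1]\to\mathbb R^2$. Each arc is the graph of a smooth function that is either strictly concave (a *curved* node) or affine (a *straight* node).

Rules are called *links*. A link has a curved parent $\gamma$ and children $(\gamma^y,\varphi_y)$ for $y=0,1$. All configurations of straight nodes are declared safe. A network *extends* an automaton if the automaton's states are curved nodes with the same safe configurations.

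The *grid* of a straight node consists of $\lceil1/\delta\rceil+1$ equally spaced points, including its endpoints. Every point of the node equals $(1-\delta)u+\delta w$ for some grid point $u$ and some point $w$ of the node.

**Lemma 2.** Suppose the nodes have pairwise disjoint ranges of slopes inside $(s_-,s_+)$. Then they can be translated onto disjoint parts of the graph of a concave $C^1$ function $F:\mathbb R\to\mathbb R$ with $s_-\le F'\le s_+$. Between consecutive nodes, $F''=-1$. The tangent at any point of a curved node meets
$$C=\{v:v_2\le F(v_1)\}$$
only at that point.

*Proof.* Arrange the nodes by decreasing slope and join them by parabolic pieces with second derivative $-1$. Continue both ends by such pieces until the slopes reach $s_\pm$, and then by rays. ∎

## 3. Model (I): one noisy bit

### 3.1 The network

A triple $(a,b,c)$ with $a,b>0$ and $c\ge0$ denotes the arc $(ax,\ bx-\varepsilon cx^2)$. As $\varepsilon\to0$, its slopes tend to its *ratio* $b/a$.

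Each link will have a probability $p\in(0,1)$ and a player $i$ such that
$$\gamma(x)-\delta\big[(1-p)\gamma^0(\varphi_0x)+p\gamma^1(\varphi_1x)\big]\quad\text{and}\quad\gamma_i^1(\varphi_1x)-\gamma_i^0(\varphi_0x)\quad\text{are constant.}\tag{1}$$
This condition survives translation of the nodes.

Start from an automaton given by Lemma 1. Unspecified maps below are the identity.

1. State $q$ is the node $(1,s_q,1)$. For each multiplier $\alpha$, add the node $e_{q,\alpha}=(\delta^{-2},\delta\alpha s_q,\delta\alpha^2)$. Choose the $s_q$ so that all the ratios $s_q$ and $\delta^3\alpha s_q$ are distinct. This is possible because $\delta^3\alpha\ne1$.

2. For each rule at $q$, with guard $J$ and successors $(q_m,\alpha_mx)$, add nodes $h_1,h_2=\delta^{-1}(1,s_q\pm\beta,1)$. Link $q$ to them with guard $J$, $p=\frac12$ and $i=1$.

3. Give $h_m$ a link with child $\gamma^1=e_{q_m,\alpha_m}$, guard $[0,1]$ and $i=1$. Give $e_{q,\alpha}$ a link with child $\gamma^1=q$, map $\varphi_1x=\alpha x$, guard $[0,\min(1,1/\alpha)]$ and $i=2$. In both cases the other child is the new node
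$$\gamma^0=(\gamma/\delta-p\,\gamma^1\circ\varphi_1)/(1-p),$$
called a *sink*. For small $p$ its coefficients are positive, and its ratio is strictly monotone in $p$.

4. Give each sink $(a,b,c)$ a twin $(a,b',c)$ with $b'$ near $b$. Cover $[0,1]$ by finitely many subintervals $J=[x_J,x_J+\delta]$. For each $J$, give the sink a link with $p=\delta$, $i=1$ and $\varphi_0x=\varphi_1x=(x-x_J)/\delta$. Child 1 is the twin. Child 0 is the straight node
$$\Big(a,\ \frac{b-\delta b'-2\varepsilon cx_J}{1-\delta},\ 0\Big).$$
Do the same with the sink and its twin exchanged.

Substitution verifies (1) in every case. All configurations of sinks and twins are safe, so the network extends the automaton.

Choose the parameters $\beta,p,b'$ one at a time, so that each new limiting slope differs from all earlier ones. The straight children of a given sink or twin share a limiting slope, but have distinct slopes for $\varepsilon>0$. So for small $\varepsilon$, Lemma 2 applies with $s_->0$. Place the nodes accordingly.

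Let $j\neq i$. Differentiating (1) shows that $d\gamma_j/d\gamma_i$ is an average of the corresponding derivatives of the children. Hence the parent point lies horizontally between the two child points. For each $h$, the increment $F(z+h)-F(z)$ is monotone in $z$. It follows that, for $x\in J$ and $d\in\mathbb R^2$,
$$\gamma^y(\varphi_yx)+d\in C\ \text{ for both }y\quad\Longrightarrow\quad\gamma(x)+d\in C.\tag{2}$$

### 3.2 The game

A *move* is a triple $(u,p,\Delta)$ consisting of a payoff vector, a probability in $(0,1)$ and a possibly degenerate rectangle $\Delta=\prod_k[\Delta_k^-,\Delta_k^+]$.

Given finitely many moves, let each player's actions be the moves and two signs $+,-$. The payoffs and signals are as follows.

- If both players choose the same move, the payoff is $u$ and signal 1 has probability $p$.
- If player $k$ plays $+$ against a move, signal 1 has probability $(1+p)/2$, and she gets $u_k-\frac{\delta(1-p)}{2(1-\delta)}\Delta_k^+$.
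- If she plays $-$ against a move, signal 1 has probability $p/2$, and she gets $u_k+\frac{\delta p}{2(1-\delta)}\Delta_k^-$.
- If both play signs, player 1 gets $0$ when the signs agree, and player 2 gets $0$ when they differ.

Let $R_k$ be the largest absolute payoff of player $k$ specified so far. All her remaining payoffs equal the penalty $-3R_k/(1-\delta)$. All remaining signal probabilities equal $\frac12$.

Player $k$ has a reply worth at least $-R_k$ to every action, so her equilibrium payoffs lie in $[-R_k,R_k]$. A penalty therefore never occurs in equilibrium, and is never a profitable deviation. Every profile other than a common move penalizes someone.

At a common move, the two sign deviations are unprofitable exactly when $w^1-w^0\in\Delta$. So the generated payoffs are exactly
$$v=(1-\delta)u+\delta[(1-p)w^0+pw^1],\qquad w^1-w^0\in\Delta.$$

Let $z$ be the point of node $q_0$ at $x=1$. Put $v^*=(L,\,s_-L/2)$, which lies in the interior of $C$ for large $L$. We use three kinds of moves.

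- **Link moves.** For each link, $(1-\delta)u$ is the first constant in (1), and $\Delta=\{\gamma^1(\varphi_1x)-\gamma^0(\varphi_0x):x\in J\}$. This set is an axis-parallel segment with rational endpoints.
- **Grid moves.** For each grid point $u$, take the move $(u,\frac12,\{0\})$.
- **The jackpot.** Take $p=\frac12$, $\Delta=\{z-v^*\}$ and $u=v^*-\frac{\delta(z-v^*)}{2(1-\delta)}$. This move generates $v=(1-\delta)v^*+\delta w^0$.

### 3.3 Analysis

**The inclusion $E\subseteq C$.** Let $t\ge0$ be least with $E\subseteq C+t\mathbf 1_2$.

In a link move, there are $x\in J$ and $d$ with $w^y=\gamma^y(\varphi_yx)+d$ for both $y$. Then
$$v=(1-\delta)\gamma(x)+\delta(\gamma(x)+d).\tag{3}$$
Applying (2) to $d-t\mathbf 1_2$ gives $v\in C+\delta t\mathbf 1_2$. The other moves give the same conclusion directly. So $t\le\delta t$, and $t=0$.

**A point of a curved node lies in $E$ exactly when it is safe.** The safe points of all nodes generate themselves, by link moves and grid moves.

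Conversely, let $v\in E$ lie on a curved node. It is extreme in $C$, so it lies in $B(E)$. A grid move or the jackpot would force $v$ to equal a grid point or $v^*$, which it does not. So $v$ comes from a link move, and (3) forces $d=0$. Thus $v$ is the parent point and both child points lie in $E$. By the definition of safety, all such points $v$ are safe.

**The gap.** The functional $\psi(v)=v_2-F'(z_1)v_1$ is maximized over $C$ only at $z$. For large $L$, we have $\psi(v^*)\le\psi(u)$ for every link or grid move. Every generated payoff then satisfies $\psi(v)\ge(1-\delta)\psi(v^*)+\delta\min_E\psi$. Hence $\psi\ge\psi(v^*)$ on $E$.

If the jackpot is ever used, then
$$\psi(w^1)=\psi(w^0)+\psi(z)-\psi(v^*)\ge\psi(z),$$
so $z=w^1\in E$.

If the machine halts, then $z\notin E$ and the jackpot is never used. So $E$ lies in the convex hull of the other moves' payoffs, which does not depend on $L$. If the machine runs forever, the jackpot generates $v^*$ from $(w^0,w^1)=(v^*,z)$, so $v^*\in E$.

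Finally, divide player $k$'s payoffs by $v_k^*$. As $L\to\infty$, the data of the link and grid moves tend to $0$, and $R_k\to(1-\delta/4)/(1-\delta)$. A large $L$ proves Theorem 1 for model (I).

## 4. Observed actions: block games

We build games with $n$ players from two kinds of blocks. Each block has a *floor* $f$, whose coordinates may be $-\infty$.

- A **plain block** has a payoff vector $u$ and one *working action* for each player.
- A **betting block**, used only when $n=2$, has a *mixer* $i$, a partner $j$, vectors $u^0,u^1$ and numbers $b_0,b_1$. The mixer has two working actions $y=0,1$. The partner has one working action and a *bet*.

Choose a *threat point* $o$, and translate all data so that $o=0$. Each player has her block actions and one further action, *quit*. The payoffs are as follows.

- If all players work in the same block, the payoff is $u$ or $u^y$.
- Quitting pays player $k$ the amount $\max(f_k,0)/(1-\delta)$ if all the others work in one block with floor $f$. Otherwise it pays $0$.
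- A bet pays $b_y/(1-\delta)$ against working action $y$ of its own block. Otherwise it pays $0$.
- In every remaining case a working action pays $-R_k/(1-\delta)$. Here $R_k>0$ is the largest absolute value of player $k$'s other payoffs.

Quitting guarantees $0$, and quitting by everyone is a stage equilibrium with payoff $0$.

**Lemma 3.** If $v\in B(E)$, then either $v=(1-\delta)o+\delta w$ with $w\in E$ (the *idle* case), or there are a block and a vector $\tilde v\ge v$ with $\tilde v\ge f$ and the following property.

- For a plain block, $\tilde v=(1-\delta)u+\delta w$ with $w\in E$.
- For a betting block, there are $w^0,w^1\in E$ and a distribution $(1-p,p)$ on $y$ such that, with $Z^y=(1-\delta)u^y+\delta w^y$,
$$\tilde v_i\le Z_i^y\ \text{ for }y\text{ in the support},\qquad(1-p)b_0+pb_1\le\tilde v_j\le(1-p)Z_j^0+pZ_j^1.\tag{4}$$

In pure strategies, $\tilde v=v$.

Conversely, let $\tilde v$ be at least $f$ and at least $o$. Suppose it satisfies the plain equation, or (4) with equalities, for some continuation vectors. Then it is generated by those vectors together with $o$.

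*Proof.* If no working action is used, the stage payoff is $0$, and we are in the idle case.

Otherwise, fix any block in which someone works with positive probability. A working action gives a negative total payoff unless all the others work in that block. Since $v\ge0$, every player must work in the block with positive probability.

Let $\pi_k>0$ be the probability that all players other than $k$ do so. Put $\tilde v_k=v_k/\pi_k$, and let $p$ be the mixer's conditional probability of $y=1$.

Continuation payoffs are nonnegative. So quitting yields at least $\pi_kf_k$, and betting yields at least $\pi_j((1-p)b_0+pb_1)$. This gives the lower bounds.

For the upper bounds, compute $v_k$ from a working action in the support and discard the negative terms. For a plain block, then raise $\tilde v$ to its upper bound.

For the converse, follow every other action profile by the continuation $o$. ∎

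Sections 5 and 6 prove the next statement for models (II) and (III), respectively.

**Proposition 4.** From an automaton of Lemma 1, one can compute blocks, a closed convex set $C$, and points $z(q,x)\in\partial C$ that are rational for rational $x$, with the following properties.

1. $C$ is an intersection of half-spaces whose outer normals lie in a compact subset of $(0,\infty)^n$.
2. Add any finitely many plain blocks with $u\in\operatorname{int}C$. Take any threat point below a certain computable point of $\operatorname{int}C$. Then $E\subseteq C$, and $z(q,x)\in E$ exactly when $(q,x)$ is safe. In model (II), the safe points are attained without public randomization.

By property 1, if $z\in\partial C$, $w\in C$ and $w\ge z$, then $w=z$. Also, $\operatorname{int}C$ contains points with any prescribed value of one coordinate and all other coordinates as low as we like.

**Proof of Theorem 1 for (II) and (III).** Put $z=z(q_0,1)$. Let $U$ be an upper bound on all coordinates of the vectors $u,u^y$ and of the admissible threat points. Add two plain blocks.

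- **The top block** has $u'\in\operatorname{int}C$, chosen so that $z'=(1-\delta)u'+\delta z$ satisfies $z'_n>U$. Its floor is $z'_k$ for $k<n$, and $-\infty$ for $k=n$.
- **The jackpot block** has $u''\in\operatorname{int}C$ with $u''_1=L$ and $u''_n\le U$. Put $z''=(1-\delta)u''+\delta z'$. Its floor is $z''_n$ in coordinate $n$, and $-\infty$ elsewhere.

Take $o\le z',z''$, with $o_1$ independent of the large number $L$. If the machine runs forever, then $z$, $z'$ and $z''$ are equilibrium payoffs.

Suppose that $h=\max_Ev_n\ge z'_n$. The idle case and all blocks except the top block give $v_n\le(1-\delta)U+\delta h<h$. So the maximum comes from the top block. Its continuation then satisfies $w\ge z$, which gives $z=w\in E$.

Therefore, if the machine halts, $h<z'_n$. The jackpot block requires $w_n\ge z_n'$, so it cannot occur in Lemma 3. Thus $\max_Ev_1\le\max(U,u_1')$, independently of $L$.

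After translating by $o$, divide player 1's payoffs by $z_1''-o_1$. As $L\to\infty$, this bound on $v_1$ tends to $0$, and $R_1\to1/(1-\delta)$. Take $L$ large, and scale the other players' stage payoffs into $[-\eta,\eta]$. ∎

Both proofs of Proposition 4 use an elementary observation.

**(∗)** Suppose a planar arc has one increasing and one decreasing coordinate. Any $v$ above the arc's coordinatewise minimum is comparable with some point of the arc.

To see this, take the point with first coordinate $v_1$. If there is none, take the rightmost point.

## 5. Model (II): mixed strategies

Here the mixer's action plays the role of the noisy signal. The partner prefers action 0, but is tempted to bet if action 0 is too likely. On the efficient frontier, this determines the mixing probability.

The resulting relation between payoffs is fractional-linear, so we use hyperbolas instead of parabolas.

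### 5.1 The network

The *shape* $(\sigma_1,\kappa_1;\sigma_2,\kappa_2)$, with $\sigma_k>0$ and $\kappa_1+\kappa_2\ge0$, denotes the arc
$$g(x)=\Big(\frac{\mu\sigma_1x}{1+\mu^2\kappa_1x},\ \frac{-\mu\sigma_2x}{1-\mu^2\kappa_2x}\Big),\qquad\text{with slope}\quad-\frac{\sigma_2}{\sigma_1}\Big(\frac{1+\mu^2\kappa_1x}{1-\mu^2\kappa_2x}\Big)^2.$$
It is curved if $\kappa_1+\kappa_2>0$, and straight otherwise. As $\mu\to0$, its diameter and its second derivative as a graph tend to $0$. Its slope tends to minus its *ratio* $\sigma_2/\sigma_1$. The arc $\delta g(\alpha x)$ has the pairs $(\delta\alpha\sigma_k,\alpha\kappa_k)$.

Each link has a mixer $i$ and a partner $j$. We require that both arcs $\delta g^y\circ\varphi_y$ have the parent's $i$th pair $(\sigma_i,\kappa_i)$. Their $j$th pairs must be $(\sigma^y,\kappa')$, with a common $\kappa'\ne\kappa_j$, and must satisfy
$$\nu_0>0>\nu_1,\qquad\text{where}\quad\nu_y=\frac{\sigma^y-\sigma_j}{\kappa'-\kappa_j}.\tag{5}$$

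**Fans.** Let $g$ be a node, $i$ a mixer, and $(h_m,\alpha_m)$ for $1\le m\le r$ a list of targets. All these nodes have positive $\kappa$'s.

Suppose $\delta^mh_m(\alpha_mx)$ has the same $i$th pair as $g$. Suppose also that its $j$th pair $(\sigma^{(m)},\kappa^{(m)})$ satisfies
$$(\sigma^{(m)}-\sigma_j)(\kappa^{(m)}-\kappa^{(m-1)})<0,\qquad\text{where }\kappa^{(0)}=\kappa_j.\tag{6}$$
Append a straight target $h_{r+1}$ with $\alpha_{r+1}=1$, $\kappa^{(r+1)}=-\kappa_i$ and any $\sigma^{(r+1)}>\sigma_j$. It also satisfies (6).

Put $g_0=g$. For $m=1,\dots,r+1$, obtain $g_m$ from $g_{m-1}/\delta$ in two steps. Replace its $\kappa_j$ by $\kappa^{(m)}$. Then perturb its $\sigma_j$ slightly, with the sign of $\kappa^{(m)}-\kappa^{(m-1)}$.

Link $g_{m-1}$ to child 0 equal to $(g_m,x)$ and child 1 equal to $(h_m,\alpha_mx)$. For small perturbations these links satisfy (5). As the perturbations vanish, $\nu_0\to0$ and $\nu_1$ has a negative limit. The ratio of child 0 tends to that of its parent.

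The last node $g_{r+1}$ is straight. So this chain of links, which we call a *fan*, requires exactly that all the targets be safe.

**Rules.** State $q$ has shape $(1,1;s_q,1)$, with distinct numbers $s_q$. Consider a rule at $q$ with successors $(q_m,\alpha_mx)$, $m=1,2$. Put $k_m=1/(3+m)$ and add the nodes
$$e_m=(\delta^{-m},1;X_m,k_m),\quad e_m'=(Y_m,k_m;X_m/\delta,k_m),\quad e_m''=(Y_m/\delta,k_m;\delta\alpha_ms_{q_m},\alpha_m).$$
Use the following fans, giving every link the guard of the rule.

| From | Mixer | Targets |
|---|---|---|
| $q$ | 1 | $(e_1,1),(e_2,1)$ |
| $e_m$ | 2 | $(e_m',1)$ |
| $e_m'$ | 1 | $(e_m'',1)$ |
| $e_m''$ | 2 | $(q_m,\alpha_m)$ |

In each row the mixer's pairs match. Condition (6) holds for large $X_m,Y_m$: in the first two rows $\sigma$ rises and $\kappa$ falls, and in the last two the reverse happens. The network extends the automaton.

Choose the $X_m$, the $Y_m$ and the straight targets so that all states and targets have distinct ratios. Fix $S\ge2$ with all these ratios in $(1/S,S)$. We will choose the perturbations so that all nodes have distinct ratios in that interval.

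For small $\mu$, Lemma 2 then gives $F$ and $C$ with $-S\le F'\le-1/S$, and $F'$ is 1-Lipschitz. Write $\gamma,\gamma^y$ for the translated arcs. Let $z(q,x)$ be the point of node $q$ at $x$.

### 5.2 The blocks

Let $N$ be a constant, chosen below. For each link put
$$\theta=1-N\mu,\qquad a_y=\frac{\sigma^y/\theta-\sigma_j}{\mu(\kappa'-\kappa_j)},\qquad\rho(x)=\theta\,\frac{1\pm\mu^2\kappa_jx}{1\pm\mu^2\kappa'x},$$
with sign $+$ if $j=1$ and $-$ if $j=2$. For any constant $a$,
$$\rho g_j+(1-\rho)a=(1-\theta)a\pm\frac{\mu\theta\,[\sigma_j+a\mu(\kappa'-\kappa_j)]\,x}{1\pm\mu^2\kappa'x}.$$
For $a=a_y$, the right side equals $(1-\theta)a_y+\delta g_j^y(\varphi_yx)$.

Put $b_y=a_y+\gamma_j(0)$. The identity shows that there are constant vectors $u^y$ with
$$A^y(x):=(1-\delta)u^y+\delta\gamma^y(\varphi_yx)=\gamma(x)+(1-\rho(x))(b_y-\gamma_j(x))\mathbf 1_j.\tag{7}$$
These data define the betting block of the link. Its floor is the coordinatewise minimum of $\gamma$ on the guard $J$.

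Add a plain block with no floor for each grid point. Take the threat point strictly below all nodes.

As $\mu\to0$, we have $\mu a_y\to\nu_y$ and $1-\rho=N\mu+O(\mu^2)$. So the last term of (7) tends to $N\nu_y\mathbf 1_j$. For small $\mu$, there is also $p^*=p^*(x)\in(0,1)$ with
$$(1-p^*)b_0+p^*b_1=\gamma_j(x).$$
By (7), $\gamma(x)$ satisfies (4) with equalities, using $p=p^*$ and the child points as continuations. Hence **all safe points are equilibrium payoffs.**

Let $\lambda=|d\gamma_j/d\gamma_i|$ at $x$. Let $\lambda_y$ be the same quantity for child $y$ at $\varphi_yx$. All three lie in $[1/S,S]$. Differentiate (7) and average with the weights $(1-p^*,p^*)$. The terms containing $\rho'$ cancel, leaving
$$(1-p^*)\lambda_0+p^*\lambda_1=\rho\lambda.\tag{8}$$

**Choice of constants.** Put
$$\delta_1=\frac{1+2\delta}3,\qquad\delta_2=\frac{2+\delta}3,\qquad\tau=\frac{1-\delta}{3(1+S)^2}.$$
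By (7), as $\mu\to0$,
$$(1-\delta)(u^y-\gamma(x))=\delta\big(\gamma(x)-\gamma^y(\varphi_yx)\big)+(N\nu_y+o(1))\mathbf 1_j.$$
By the construction in Lemma 2, the sup-norm distance between points of two nodes is at most $S$ times the difference of their ratios, plus $o(1)$. In particular, it is eventually below $S^2$.

First choose $N$ so that $N|\nu_1|>3S^3$ for every link and all sufficiently small perturbations. Next choose the perturbations small, keeping all ratios distinct. Finally choose $\mu$ small. Then every link satisfies, throughout its guard,
$$u^1\in C,\qquad u^0\in C+\tau\mathbf 1,\qquad A_j^0-A_j^1\ge1,\qquad\delta/\delta_1\le2\rho-1<1.\tag{9}$$

### 5.3 The inclusion $E\subseteq C$

Let $t\ge0$ be least with $E\subseteq C+t\mathbf 1$. Plain blocks and the idle case give vectors in $C+\delta t\mathbf 1$.

For a betting block, (4) gives $\tilde v\le(1-p)Z^0+pZ^1$. By (9), $\tilde v\in C+((1-\delta)\tau+\delta t)\mathbf 1$. It follows that $t\le\tau$ and $\tilde v\in C+\tau\mathbf 1$.

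We now improve this to $\tilde v\in C+\delta_2t\mathbf 1$. By (∗), $\tilde v$ is comparable with some $\gamma(x)$, $x\in J$. If $\tilde v\le\gamma(x)$, we are done. So assume $d=\tilde v-\gamma(x)\ge0$. The tangent to $C$ at $\gamma(x)$ gives $d_i\le\tau(1+S)$.

Abbreviate $\gamma^y(\varphi_yx)$ to $\gamma^y$. For $y$ in the support, (4) and (7) give $d_i\le\delta(w_i^y-\gamma_i^y)$. The tangent at $\gamma^y$ gives
$$(w_j^y-\gamma_j^y)+\lambda_y(w_i^y-\gamma_i^y)\le t(1+\lambda_y).$$
Combining these,
$$\delta(w_j^y-\gamma_j^y)\le\xi_y:=\delta t(1+\lambda_y)-\lambda_yd_i.\tag{10}$$

We have $|\xi_0-\xi_1|\le S(1+S)\tau<1$. By (7) and (9), the number $D=A_j^0-A_j^1+\xi_0-\xi_1$ therefore satisfies
$$0<D\le2(1-\rho)(b_0-b_1).$$
The betting inequality in (4) says $(p^*-p)(b_0-b_1)\le d_j$. The last inequality in (4), together with (8) and (10), now gives
$$\begin{aligned}d_j&\le(1-p^*)\xi_0+p^*\xi_1+(p^*-p)D\\&\le\delta t(1+\rho\lambda)-\rho\lambda d_i+2(1-\rho)d_j.\end{aligned}\tag{11}$$
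Using $d\ge0$ and (9), we obtain
$$d_j+\lambda d_i\le\delta_1t(1+\lambda).$$

So the point $\tilde v-\delta_2t\mathbf 1$ lies at least $(1-\delta)t/3$ below the tangent at $\gamma(x)$. Its horizontal distance from $\gamma(x)$ is at most $t(1+S)$. Over that distance, $F$ falls below its tangent by at most
$$\tfrac12t^2(1+S)^2\le\tfrac16(1-\delta)t.$$
Hence $\tilde v-\delta_2t\mathbf 1\in C$.

It follows that $t\le\delta_2t$, so $t=0$. Moreover, every vector $\tilde v$ from Lemma 3 lies in $C$.

### 5.4 Equilibrium points on curved nodes are safe

Let $v\in E$ lie on a curved node. It is extreme and coordinatewise maximal in $C$. So $v\in B(E)$ and $\tilde v=v$.

The plain and idle cases would force $v=u$ or $v=o$, and none of these points lies on a curved node. Thus $v$ comes from a betting block. By (∗), $v=\gamma(x)$ for the parent of that block and some $x\in J$.

Apply (11) with $t=0$ and $d=0$. It reads $0\le(p^*-p)D\le0$. So $p=p^*\in(0,1)$, and (10) holds with equality for both $y$.

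Consequently $w^y\ge\gamma^y(\varphi_yx)$, and maximality gives equality. Both child points lie in $E$. As in Section 3.3, all such points $v$ are safe. This proves Proposition 4 for model (II). ∎

## 6. Model (III): three players

Here only plain blocks are used, and public randomization does the branching. Each node is a ruled surface spanned by two edges. An interior point of a ruling is attainable only if both its ends are.

### 6.1 Nodes

A *weight* is an affine map $\lambda:[0,1]\to(0,\infty)^3$ with $\lambda_1$ strictly increasing, $\lambda_2$ constant and $\lambda_3$ strictly decreasing.

Any two of its coordinates form a basis of the affine functions. So there is a unique vector $e$ with $e_1=1$ and $\lambda(x)\cdot e\equiv0$. For each $k$, there is also a unique curve $\Gamma^k$ in the plane $v_k=0$ with
$$\lambda(x)\cdot\Gamma^k(x')=\varepsilon\big(x^2-(x-x')^2\big).\tag{12}$$
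The differences $\Gamma^k(x)-\Gamma^l(x)$ are multiples of $e$.

For $x\ne x'$, the vector $\Gamma^k(x)-\Gamma^k(x')$ has positive product with $\lambda(x)$ and negative product with $\lambda(x')$. So the two free coordinates of $\Gamma^k$ are strictly monotone in opposite directions.

A node has a weight $\lambda$, a *size* $\kappa>0$, a *normal* $\hat\lambda$, and two *edges* $\gamma^0,\gamma^1$ with sizes $\kappa^0,\kappa^1$. There are two kinds.

- A **cylinder** with edges of direction $k$ has $\hat\lambda=\lambda$ and edges $\kappa\Gamma^k\pm Ke$, both of size $\kappa$. It has a *section* $\kappa\Gamma^l$ in each direction $l$.
- A **cone** has $\kappa$ strictly between its edge sizes $\kappa^0,\kappa^1\ge0$. Its edges are $\gamma^y=\kappa^y\Gamma^1+(\kappa^y-\kappa)e$, and its normal is $\hat\lambda(x)=\lambda(x)-\varepsilon x^2\mathbf 1_1$. Its only section is $\kappa\Gamma^1$. Its edges and its section have direction 1.

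For large $K$, every section point $s(x)$ lies strictly between $\gamma^0(x)$ and $\gamma^1(x)$. Both kinds of node satisfy
$$\hat\lambda(x)\cdot\gamma^y(x')=H(x)-\varepsilon\kappa^y(x-x')^2,\tag{13}$$
with $H(x)=\varepsilon\kappa x^2$. Translating a node changes only $H$. An edge of size $0$ is a single point.

**Feeding an edge.** Let $\gamma$ be an edge of direction $k$ and size $\kappa>0$ in a node of weight $\lambda$. Let another node have weight $\lambda'$, size $\kappa'$ and a section $s$ of direction $k$. Let $\varphi$ be affine with slope $\alpha$, and let $\omega\ge1$. Suppose that
$$\lambda_l=\omega\lambda_l'\circ\varphi\quad(l\ne k),\qquad\kappa=\delta\omega\alpha^2\kappa',\qquad\lambda_k<\omega\lambda_k'\circ\varphi\ \text{ in the limit }\varepsilon\to0.\tag{14}$$

By (12), $\lambda(x)\cdot(\gamma(x')-\delta s(\varphi x'))$ does not depend on $x'$. The $k$th coordinate of $\gamma-\delta s\circ\varphi$ is constant too. Hence
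$$\gamma(x)=(1-\delta)u+\delta s(\varphi x)$$
for a constant vector $u$, and this remains true after translating the nodes.

To *feed* $\gamma$ on a guard $J$ from the second node means to include the plain block with this $u$. Its floor is the coordinatewise minimum of $\gamma$ on $J$. By default, $\varphi$ is the identity and $\omega=1$.

### 6.2 The construction

Fix $r>1$ with $\delta r^5<1$, and an integer $M>\delta^{-5}$.

Add a state $\Omega$ to the automaton. For each integer $0\le k<M$, it has a rule with guard $[k/M,(k+1)/M]$ and successor $(\Omega,Mx-k)$. All its configurations are safe.

State $q$ is a cylinder with edges of direction 1 and weight $\lambda^q(x)=\ell^q+\varepsilon(x,0,-x)$, where $\ell^q\in(1,r)^3$. Its size is $\kappa_q=1$, except that $\kappa_\Omega=M$. Let $z(q,x)$ be its section of direction 3.

**Wires.** Consider an edge of direction 1 in a node whose weight $\lambda$ has its limit in $(1,r)^3$. To *wire* this edge to $(q',\varphi)$, choose $\omega\in(r,r^2)$ and put $\lambda^*=\omega\lambda^{q'}\circ\varphi$. Give the edge the size $\kappa=\delta^3\omega\alpha^2\kappa_{q'}$, and proceed as follows.

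1. Feed the edge from a new cylinder of weight $(\lambda_1^*,\lambda_2,\lambda_3)$ and size $\kappa/\delta$, with edges of direction 2.
2. Feed both those edges from a new cylinder of weight $(\lambda_1^*,\lambda_2^*,\lambda_3)$ and size $\kappa/\delta^2$, with edges of direction 3.
3. Feed both those edges from $q'$, using $\varphi$ and $\omega$.

**Rules.** For each rule at $q$, do the following, always with the guard of the rule.

1. Feed both edges of $q$ from a new cylinder of weight $\lambda^q+\beta\mathbf 1_1$ and size $\kappa_q/\delta$, with edges of direction 1.
2. Feed its two edges from two new cones, indexed by $m=1,2$. They have weights $\lambda^q+\beta_m\mathbf 1_1$ and size $\kappa_q/\delta^2$, where $0<\beta<\beta_m<r-\ell_1^q$.
3. Wire one edge of cone $m$ to the successor $(q_m,\varphi_m)$. Choose $\omega$ so that the size of this edge differs from the size of the cone.
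4. If this edge is larger than the cone, give the other edge size $0$. This is always the case for $q=\Omega$. Otherwise wire the other edge to $(\Omega,\mathrm{id})$, which gives it size $\delta^3\omega M>\delta^{-2}$.

Every feed satisfies (14). For each edge of size $0$, add a plain block with no floor whose $u$ is that point.

**Placement.** Choose the free parameters so that the limiting weights $\ell_X$ of distinct nodes $X$ are not proportional. Choose rational vectors $P_X$ close to $\ell_X/\|\ell_X\|_2$, so that $\ell_X\cdot P_X>\ell_X\cdot P_Y$ for $Y\ne X$.

For small $\varepsilon$, these inequalities hold with $\hat\lambda_X(x)$ in place of $\ell_X$. All coordinates of all normals then lie in $[1,r^3]$.

Translate each node $X$ by $\Lambda P_X$, where $\Lambda$ is chosen last and large. Take the threat point strictly below all edges, and set
$$C=\{v:\hat\lambda_X(x)\cdot v\le H_X(x)\text{ for all nodes }X\text{ and all }x\in[0,1]\}.$$

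### 6.3 Analysis

Consider a block that feeds an edge $\gamma$ of direction $k$ in a node $X$. Put $\lambda^+(x)=\omega\hat\lambda'(\varphi x)$, where $\hat\lambda'$ is the normal of the feeding node. The block's *cap* is the bounded set
$$D=\{v\ge f:\ \lambda^+(x)\cdot(v-\gamma(x))\le0\text{ for all }x\in J\}.$$

**Claim.** If $v\in D$ and $x\in[0,1]$, then $\hat\lambda_X(x)\cdot v\le H_X(x)$. Equality forces $x\in J$ and $v=\gamma(x)$.

*Proof.* Fix $l\ne k$. By (14), for small $\varepsilon$ some number $\zeta$ is strictly above all values of $\hat\lambda_{X,k}/\hat\lambda_{X,l}$ and strictly below all values of $\lambda_k^+/\lambda_l^+$. Put
$$v'=v+(v_k-f_k)(\zeta\mathbf 1_l-\mathbf 1_k).$$
Then $v'\in D$, and $v'$ lies in the plane of $\gamma$. Also $\hat\lambda_X(x)\cdot v\le\hat\lambda_X(x)\cdot v'$, strictly unless $v=v'$.

By (∗), $v'$ is comparable with some $\gamma(x')$, $x'\in J$. The definition of $D$ then forces $v'\le\gamma(x')$. Now apply (13). ∎

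Caps move rigidly with their nodes. So for large $\Lambda$, all caps and edges of a node strictly satisfy the constraints of every other node. In particular, they lie in $C$, and $z(q,x)\in\partial C$.

**The inclusion $E\subseteq C$.** Let $t\ge0$ be least such that $E$ satisfies every constraint of $C$ with error at most $t$.

A vector $v$ generated by a feeding block satisfies $v-\gamma(x)=\delta(w-s(\varphi x))$ for all $x\in J$. Hence
$$\lambda^+(x)\cdot(v-\gamma(x))\le\delta r^2t.$$
Move $v$ toward the floor $f\in D$. All coordinates of $\lambda^+$ are at least $1$, so the point enters $D$ within $\ell_1$-distance $\delta r^2t$. Thus $v$ violates each constraint of $C$ by at most $\delta r^5t$.

The other blocks and the idle case give error at most $\delta t$. So $t=0$. It follows that each feeding block generates only points of its cap.

**Safe configurations are attained.** For each safe $(q,x)$, choose a rule that witnesses its safety. Collect the edge and section points at $x$ of $q$ and of that rule's nodes, together with the threat point.

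Each collected edge point is generated from a collected section point, or from itself if its edge has size $0$. Each section point is a convex combination of edge points. So the collection is self-generating, and $z(q,x)\in E$.

**Attained configurations are safe.** Suppose a section point $s(x)$ of a node $X$ lies in $E$. Consider the face
$$\Phi=\{v\in E:\hat\lambda_X(x)\cdot v=H_X(x)\}.$$
Each extreme point $v$ of $\Phi$ lies in $B(E)$. There are two cases.

- A feeding block generates $v$. By the Claim and the choice of $\Lambda$, the block feeds an edge $\gamma^y$ of $X$, its guard contains $x$, and $v=\gamma^y(x)$. Its continuation is then the section point of the feeding node at $\varphi x$. That point therefore lies in $E$.
- Otherwise $v=(1-\delta)u+\delta w$, where $u$ is an interior point of $C$ or an edge of size $0$. Equality in the constraint forces $u$ to be an edge of $X$. Repeating its block forever is an equilibrium, so $u\in\Phi$. Extremality gives $v=u$.

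So $\Phi$ has no extreme points other than $\gamma^0(x)$ and $\gamma^1(x)$. Both must occur, because $s(x)$ lies strictly between them. Hence every edge of $X$ with positive size is fed at $x$ from a section point that lies in $E$.

Start at $z(q,x)\in E$ and apply this repeatedly. We find a rule at $q$ whose guard contains $x$ and whose two successor points $z(q_m,\varphi_mx)$ lie in $E$. So all configurations with $z(q,x)\in E$ are safe. This proves Proposition 4 for model (III), and completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

**(a)** There is a two-counter machine for which the set of $a$ such that it halts from counters $(a,0)$ is $\Sigma_1^0$-complete [11]. In each of our games for this machine, the rational point representing $(q_0,2^{-a})$ is an equilibrium payoff exactly when the machine does not halt. This proves hardness.

For the upper bound, the iterates in Section 2.1 are effectively semialgebraic. A rational vector lies outside $E$ exactly when it lies outside some iterate. So non-membership is recursively enumerable.

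**(b)** By a theorem of Kleene, some computable infinite binary tree has no computable infinite path. Take a nondeterministic two-counter machine that guesses a path and halts on leaving the tree. It has an infinite run, so the point representing $(q_0,1)$ is an equilibrium payoff.

Suppose a computable equilibrium attains this payoff. Whenever the continuation payoff lies on a curved node, Sections 3.3 and 5.4 apply. Any move, or working action, played with positive probability belongs to a link at that point. Both outcomes of the link have positive probability, and they lead to its child points.

Positivity of a computable probability can be detected in finite time. So we can identify such a link and follow the history leading to the machine's next instruction. Only safe configurations occur, so every step is legal. This computes an infinite path in the tree, a contradiction. ∎

**Scope.** These theorems concern exact equilibria of general finite games. They do not assert undecidability for the particular Gaussian interference payoffs of [14], and they are consistent with algorithms for $\varepsilon$-equilibria. They show that any exact design method, even for two users with one bit of feedback, must exploit special structure of the game. The case of observed actions and pure strategies without public randomization is not settled here.
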